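# One-ended CMC surfaces in the absence of reflections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every smooth elliptic integrand on $\mathbb R^3$, a connected, properly embedded surface of finite topology with nonzero constant anisotropic mean curvature and at most one end is a Wulff shape. We also prove that $\mathrm{Nil}_3$ and $\widetilde{\mathrm{SL}}_2(\mathbb R)$ contain no properly embedded plane of supercritical constant mean curvature.

## 1. Introduction.

This paper belongs to the study of properly embedded surfaces of nonzero constant mean curvature initiated by Meeks [16], who proved that such a surface in $\mathbb R^3$ cannot have finite topology and exactly one end. Versions of his theorem are known in $\mathbb H^3$ [14], in $\mathbb H^2\times\mathbb R$ [6], in $\mathrm{Sol}_3$ [4], and for certain anisotropic energies [9]. All of them depend on Alexandrov reflection. We treat two settings where that method is unavailable.

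An *elliptic integrand* is a smooth, positively 1-homogeneous function $F\colon\mathbb R^3\setminus\{0\}\to(0,\infty)$ with $D^2F(\nu)$ positive definite on $\nu^\perp$. It is the support function of a smooth, strictly convex body $W$, whose boundary is the *Wulff shape*. On a surface with unit normal $\nu$, put $\xi=DF(\nu)$. Then $d\xi$ is an endomorphism of the tangent plane with real eigenvalues $\lambda_1,\lambda_2$, and $H_F=(\lambda_1+\lambda_2)/2$ is the *anisotropic mean curvature*.

Our main result is:

**Theorem 1.1.** *Let $F$ be any elliptic integrand, and let $M\subset\mathbb R^3$ be a connected, properly embedded surface of finite topology with constant $H_F=H\neq0$. If $M$ has at most one end, then $M$ is a translate of $H^{-1}\partial W$.*

The compact case is due to He, Li, Ma and Ge [12]. Gálvez, Mira and Tassi [9] proved Theorem 1.1 when $W$ is invariant under three linearly independent reflections, and to our knowledge the general case has remained open. We assume no symmetry, not even $F(-\nu)=F(\nu)$. We also show that every annular end has nonzero flux and linear area growth, as Korevaar, Kusner and Solomon [15] did for the area functional. Cylinders show that two ends can occur, and planes show that $H\neq0$ is needed.

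Next, let $\mathbb E(\kappa,\tau)$ be the simply connected homogeneous 3-manifold that fibers over the surface of curvature $\kappa$ with bundle curvature $\tau$. For $\kappa\le0$ and $\tau\neq0$ it is $\mathrm{Nil}_3$ or $\widetilde{\mathrm{SL}}_2(\mathbb R)$, and it has no reflections.

**Theorem 1.2.** *Let $\kappa\le0$, $\tau\ne0$ and $4H^2+\kappa>0$. A properly embedded, simply connected surface of constant mean curvature $H$ in $\mathbb E(\kappa,\tau)$ is a rotational sphere.*

For these spaces, this is the genus zero case of Meeks' one-end conjecture (see [17]). The range of $H$ is sharp, since entire graphs exist when $4H^2+\kappa\le0$.

Our method comes from Meeks and Ramos [18], who exclude annular ends with $H\geq1$ from hyperbolic cusps by working on the mean convex side. They lift that side to a cover and sweep it with barriers of smaller mean curvature. They also compare its volume with the area of the end, through the one-sided neighborhoods of Meeks and Tinaglia [19]. Here, lifting and sweeping produce cross-sections of bounded diameter, and the comparison of area with volume replaces the height estimates that reflection would give.

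Two questions are left open: whether anisotropic annular ends are cylindrically bounded, and whether the spaces of Theorem 1.2 contain one-ended examples of finite positive genus.

## 2. The mean convex side of an annular end.

Let $E\cong\mathbb S^1\times[0,\infty)$ be properly embedded in $X$, with unit normal $\nu$, in one of the following settings.

- **(A)** $X=\mathbb R^3$, $H_F=1$, and $W$ lies in the open unit ball.
- **(B)** $X$ is as in Theorem 1.2, and $E$ has mean curvature $H>0$ with respect to $-\nu$, where $4H^2+\kappa>0$.

In both, $X$ is a Lie group with identity $o$ and a left-invariant metric. We fix a diffeomorphism with $\mathbb R^3$ in order to speak of coordinate balls, and write $B_s(p)$ for open metric balls. The *inner side* of $E$ is the side opposite to $\nu$. Constants $c,C>0$ depend only on $E$, $X$ and $F$. A point is *far* if it lies outside a fixed, sufficiently large compact set.

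In setting (A), comparison of second fundamental forms at a contact point $x$ gives, for $t>0$:

$$
\begin{aligned}
y+tW\text{ touches }E\text{ from the inner side}&\ \Rightarrow\ y=x-t\xi,\quad 1-t\lambda_i\ge0;\\
y-tW\text{ touches }E\text{ from the outer side}&\ \Rightarrow\ y=x+t\xi,\quad 1+t\lambda_i\ge0.
\end{aligned}\tag{2.1}
$$

In the first case $t\le1$. We put $\mathcal B=2W$ in setting (A). In setting (B), let $\mathcal B$ be the closed ball bounded by a rotational sphere of mean curvature $H'\in(\sqrt{-\kappa}/2,H)$; these spheres are embedded (see [8]). We arrange that $o\in\operatorname{int}\mathcal B$ and set $b=\operatorname{diam}\mathcal B$. In both settings, *no left translate of $\mathcal B$ touches the interior of $E$ from the inner side, even locally.*

Choose an open coordinate ball $B_0\supset\partial E$ with boundary transverse to $E$, and let $\Delta$ be the noncompact component of $E\setminus B_0$. It divides $X\setminus B_0$ into two closed connected regions: $\Omega$ on the inner side and $U$ on the outer side. Put $\Gamma=\Omega\cap\partial B_0$.

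**Lemma 2.1.** *Let $O\subset X\setminus\overline B_0$ be open, let $V$ be a component of $U\cap O$, and let $g_s\mathcal B\subset O$ be a continuous path of translates. If one of them meets $V$, then all do. The same holds in any covering space of $O$.*

*Proof.* Otherwise some $g_s\mathcal B$ meets $V$ while its interior does not. A common point lies on $\Delta$, and $V=U$ near that point. So $g_s\mathcal B$ touches $E$ from the inner side, which is impossible. ∎

Sliding from a far point of $\Delta$, we see that $q\mathcal B$ meets $U$ for every far $q$. Hence each far point of $\Omega$ is joined to $\Delta$ by a path in $\Omega$ of length at most $b$. Since $\Delta$ has one end, so does $\Omega$.

The next lemma adapts a linking argument of Meeks [16].

**Lemma 2.2.** *There is an open coordinate ball $O_1\supset B_{b+2}(o)$ such that, for every far $q$, any two points of $U\cap B_{b+2}(q)$ can be joined in $U\cap qO_1$.*

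*Proof.* Fix loops $c_1,c_2$ with linking number $\pm1$ whose open $(b+1)$-neighborhoods $T_1,T_2$ are disjoint. For instance, let $c_1$ project onto a large circle in the base, and let $c_2$ be a long segment of the fiber over its center, closed up far away. Let $O$ be a coordinate ball containing the $(b+1)$-neighborhood of a bounded path-connected set that contains $c_1$, $c_2$ and $B_{b+2}(o)$. Let $O_1$ be a larger concentric ball.

Translate $E$ so that $q=o$, and enlarge $O$ slightly so that $\partial O$ is transverse to $\Delta$. Suppose that distinct components $U_1,U_2$ of $U\cap\overline O$ meet $B_{b+2}(o)$. By Lemma 2.1, $U_i$ meets $c_i(0)\mathcal B$. Let $V_i\subset U_i$ be a component of $U\cap T_i$ meeting $c_i(0)\mathcal B$.

We claim that if a loop $\gamma$ outside $T_i$ has nonzero linking number with $c_i$, then it has nonzero linking number with some loop in $V_i$. If not, $V_i$ lifts homeomorphically to a set $\widetilde V_i$ in the infinite cyclic cover of $T_i$ defined by linking with $\gamma$. Lift the periodic family $c_i(s)\mathcal B$, $s\in\mathbb R$, so that its initial member meets $\widetilde V_i$. The part of $\widetilde V_i$ over the compact set $\bigcup_sc_i(s)\mathcal B$ is compact, while the lifted family leaves every compact set. This contradicts Lemma 2.1.

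Apply the claim to $c_2$ to obtain a loop $\gamma_1\subset V_1$. Then apply it to $\gamma_1$ to obtain $\gamma_2\subset V_2$ with $\operatorname{lk}(\gamma_1,\gamma_2)\ne0$.

By the Mayer–Vietoris sequence of $\overline O$, the map $H_1(U_i\cap\Delta)\to H_1(U_i)$ is onto. The compact surface $U_i\cap\Delta$ is planar, so its boundary curves generate its first homology. Thus $\gamma_i$ is homologous in $U_i$ to a cycle in $\partial O$. Disjoint cycles on a sphere have linking number zero, which is a contradiction. ∎

**Proposition 2.3.** *There are $L>0$ and a divergent sequence $p_n\in\Omega$, with $\operatorname{dist}(p_n,p_{n+1})\le L/2$, such that $\Gamma$ lies in a bounded component $P_n$ of $\Omega\setminus\overline B_{L/2}(p_n)$.*

*Proof.* We use a triangle argument in the spirit of Gromov and Lawson [11]. Let $\ell=\operatorname{diam}O_1$. For $x,y\in\Omega$, let $d(x,y)$ be the least number of paths in $\Omega$, each of diameter at most $\ell$, whose concatenation joins $x$ to $y$. This integer-valued metric satisfies $\operatorname{dist}\le\ell d$ and is bounded on compact sets. Fix $x_0\in\Gamma$ and put $\rho=d(x_0,\cdot)$.

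**Claim.** *For large $n$, if $\rho(x)=\rho(y)=n$ and a path $\beta\subset\{\rho\ge n\}$ joins $x$ to $y$, then $d(x,y)<60$.*

Suppose that $d(x,y)\ge60$. Let $\alpha_x,\alpha_y$ be concatenations of $n$ paths as above, from $x_0$ to $x$ and to $y$. They form a loop $\gamma$ with $\beta$. Define $\Phi_0=(s,t)=(n-\rho,\,d(x,\cdot))$. The triangle inequality gives

$$t\le s+1\ \text{ on }\alpha_x,\qquad s\le0\ \text{ on }\beta,\qquad s+t\ge59\ \text{ on }\alpha_y.$$

A partition of unity subordinate to small connected open sets gives a smooth map $\Phi\colon\Omega\to\mathbb R^2$ with $|\Phi-\Phi_0|_\infty\le1$. It sends the three sides of $\gamma$ into the half-planes $\{t\le s+3\}$, $\{s\le1\}$ and $\{s+t\ge57\}$. The complement of their union is a triangle containing $(10,30)$. Choose a regular value $z$ of $\Phi$ and of $\Phi|_\Delta$ within distance 1 of $(10,30)$. Then $\Phi(\gamma)$ has winding number $\pm1$ about $z$.

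By Mayer–Vietoris, $H_1(\Delta)\to H_1(\Omega)$ is onto. Moreover, the curves of $\partial\Delta$ generate $H_1(\Delta)$. So there is a 2-chain $\Sigma$ in $\Omega$ whose boundary is $\gamma$ plus a cycle in $\Gamma$. For large $n$ we have $\Phi(\Gamma)\subset\{s\ge20\}$, and $Z=\Phi^{-1}(z)$ is a compact 1-manifold of far points with boundary in $\Delta$. After $\Sigma$ is pushed slightly off $\Delta$, its intersection number with $Z$ is therefore $\pm1$.

Divide $Z$ into arcs of diameter less than 1, and join each division point to $\Delta$ by a path in $\Omega$ of length at most $b$. This writes $Z$ as a sum of arcs $\alpha_i\subset\Omega\cap B_{b+2}(q_i)$ with endpoints in $\Delta$, where $q_i\in Z\cap\alpha_i$. By Lemma 2.2, the class of $\alpha_i$ vanishes in

$$H_1(\Omega\cap q_iO_1,\Delta\cap q_iO_1)\cong H_1(q_iO_1,U\cap q_iO_1)\cong\widetilde H_0(U\cap q_iO_1).$$

Hence $\alpha_i$ bounds, relative to $\Delta$, in the component of $\Omega\cap q_iO_1$ containing $q_i$. On that component $d(q_i,\cdot)\le1$. Thus $Z$ bounds relative to $\Delta$ inside $\{|\Phi_0-(10,30)|_\infty\le3\}$, which misses $\gamma\cup\Gamma$. The intersection number is then zero, and this contradiction proves the claim.

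Locally, the values of $\rho$ differ by at most 1. So, for large $n$, every proper ray in $\Omega$ starting in $\Gamma$ has a point with $\rho=n$ after which it stays in $\{\rho\ge n\}$. Let $p_n$ be such a point on one fixed ray. Since $\Omega$ has one end, the tails of any two rays can be joined in $\{\rho\ge n\}$. By the claim, every proper ray from $\Gamma$ meets $B_{60\ell}(p_n)$.

Next, $p_{n+1}$ is joined to a point with $\rho=n$ by a path of diameter at most $\ell$, and $\rho\ge n$ along this path. The claim gives $d(p_n,p_{n+1})\le60$. Finally, $p_n$ diverges, so $\overline B_{60\ell}(p_n)$ eventually misses a fixed compact connected subset of $\Omega$ containing $\Gamma$. Take $L=120\ell$ and discard finitely many terms. ∎

Note that each compact subset of $\Omega$ lies in $P_n$ for large $n$.

We also need three known kinds of local estimate. Part (a) follows De Philippis and De Rosa [5], part (b) follows Ilmanen [13], and part (c) follows Choi and Schoen [3]. We write $A$ for the second fundamental form and $K$ for the Gauss curvature.

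**Lemma 2.4.** *There is $s_0\in(0,1)$ such that the following hold for $s\le s_0$ and far $q$.*

*(a) If $q\in\Delta$, the component of $\Delta\cap B_s(q)$ through $q$ has area at least $cs^2$.*

*(b) If $S$ is a union of components of $\Delta\cap B_{4s}(q)$, then $\int_{S\cap B_s(q)}|A|^2\le Cs^{-2}\operatorname{Area}(S)$.*

*(c) If $q\in\Delta$ and $|A|(q)\ge1/s$, then $\int|A|^2\ge c$ over the intrinsic ball of radius $s/2$ about $q$.*

*Proof.* (a) In setting (B) this follows from the monotonicity formula. In setting (A), the component $S$ separates $B_s(q)$. For $y\in B_{cs}(q)$, expand $y+tW$ or $y-tW$, according to the side containing $y$, until it touches $S$. By (2.1), $y=x\mp t\xi(x)$ with $x\in S$, $t\le s$ and $1\mp t\lambda_i\ge0$. At such points the Jacobian of $(x,t)\mapsto x\mp t\xi$ is

$$F(\nu)(1\mp t\lambda_1)(1\mp t\lambda_2)\le F(\nu)(1+t)^2.$$

The area formula gives $cs^3\le Cs\operatorname{Area}(S)$.

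(b) For small $s_0$, the function $h=\operatorname{dist}(q,\cdot)$ has no local maximum on $S$, by comparison with small spheres. Let $t\in(s,2s)$ be a regular value and put $S_t=S\cap\{h\le t\}$. Each component of $S\setminus S_t$ adjacent to $S_t$ reaches $\{h=3s\}$. By (a), their number $k$ is at most $Cs^{-2}\operatorname{Area}(S)$.

Since $S$ is planar, the dual graph of the curves $\partial S_t$ is a forest, and so $-\chi(S_t)\le k$. These curves have geodesic curvature at most $(C/s+|A|)/|\nabla h|$. Let $\zeta(t)=\min\{1,(2-t/s)^+\}$. Multiply the Gauss–Bonnet formula for $S_t$ by $-(\zeta^2)'(t)$ and integrate in $t$. The coarea formula gives

$$-\int_S\zeta(h)^2K\le\frac2s\int_S\zeta(h)|A|+\frac C{s^2}\operatorname{Area}(S).$$

In both settings $K\le C-c|A|^2$, so Young's inequality yields (b).

(c) Maximize the product of $|A|$ and the distance to the boundary of the intrinsic ball. At a maximum point $y$ we have $\lambda:=|A|(y)\ge1/s$, and $|A|\le2\lambda$ within intrinsic distance $1/(4\lambda)$ of $y$. Schauder estimates for the graph equation give $|\nabla A|\le C\lambda^2$ within distance $c/\lambda$, and (c) follows. ∎

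## 3. Proof of Theorem 1.1.

Multiply $F$ by a constant, and then apply a homothety of possibly negative ratio to the surface while keeping its normal vectors. This puts us in setting (A).

The vector-valued 1-form $\omega=(\xi-x)\times dx$ is closed, since $d\omega=(\lambda_1+\lambda_2-2)\nu\,dA$. Its periods are invariant under translations. Define the *flux* of $E$ by $f=\int_{\partial E}\omega$. The period of any Jordan curve in $E$ is $0$ or $\pm f$.

If $M$ has finite topology and a single end $E$, then $\partial E$ bounds a compact subsurface, and so $f=0$. The compact case being known [12], Theorem 1.1 is a consequence of the following statement.

**Proposition 3.1.** *In setting (A), $f\neq0$. Moreover, $c|x|\le\langle f,x\rangle+C$ for all $x\in E$, and $cR\le\operatorname{Area}(E\cap B_R(0))\le CR$ for large $R$.*

We begin with the largest one-sided neighborhood of $\Delta$. For $x\in\Delta\setminus\partial\Delta$, put

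$$r(x)=\max\{t\ge0:\ x-t\xi(x)+tW\subset\Omega\}.$$

By (2.1), $r\le1$ and $r\lambda_i\le1$. Let $\Psi(x,t)=x-t\xi(x)$. Expanding $y+tW$ until it touches $\Delta$ shows that every far $y\in\Omega$ equals $\Psi(x,t)$ for some $x$ and some $t\in[0,r(x)]$. If $t<r(x)$, the body $\Psi(x,t)+tW$ meets $\Delta$ only at $x$. So $\Psi$ is injective on $\{0\le t<r\}$.

Write $\lambda_{1,2}=1\pm\mu$. The Jacobian of $\Psi$ is $F(\nu)((1-t)^2-t^2\mu^2)$, and its integral over $[0,r]$ is

$$\tfrac13F(\nu)(1-\delta),\qquad\text{where }\ \delta=(1-r)^3+r^3\mu^2\ge0.\tag{3.1}$$

Thus $\delta$ is the defect in the Heintze–Karcher inequality, in the form used in [20, 12].

**Lemma 3.2.** *For far $q\in\Delta$, let $S(q)$ be the component of $\Delta\cap B_5(q)$ through $q$. Then $\int_{S(q)}\delta\ge c$.*

*Proof.* Suppose that $\int_{S(q_j)}\delta\to0$, and let $S_j=S(q_j)-q_j$. We pass to subsequences freely.

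*Step 1: a Wulff shape appears in the limit.* Where $r\ge1/2$ and $t\le1/4$, the Jacobian of $\Psi$ is bounded below. Since $\Psi$ is injective there, the part of $S_j$ where $r\ge1/2$ has bounded area. The remaining part has $\delta\ge1/8$, so its area tends to zero.

By Lemma 2.4(b) and (c), the curvature of $S_j$ is locally bounded outside a locally finite set $\Lambda\subset B_5(0)$. Near each point outside $\Lambda$, the surfaces $S_j$ consist of boundedly many graphical sheets, which converge smoothly. On each sheet, $r\to1$ and $\mu\to0$ in measure. So $x-\xi$ is constant on each limit sheet, and that sheet lies in a translate of $\partial W$.

Since $S_j$ joins $0$ to $\partial B_5(0)$, some limit sheet meets $B_1(0)$. Translate so that this sheet lies in $\partial W$. The ball in which $S_j$ is properly embedded now contains $B_3(0)$.

The union of the limit sheets lying in $\partial W$ is open and closed in $\partial W\setminus\Lambda$, so it is all of that set. These sheets carry the outward normal, because $H_F>0$. They have multiplicity one, since the outer of two sheets with the same limit would have $r\to0$. We obtain graphs $G_j\subset S_j$ over an exhaustion of $\partial W\setminus\Lambda$, converging smoothly to it.

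*Step 2: the largest inscribed body.* Fix a closed ball about $0$ in $\operatorname{int}W$. Among the bodies $y+tW$ with $y$ in this ball and with interior disjoint from $S_j$, choose $y_j+t_jW$ with $t_j$ maximal. Since $r\to1$ in measure on $G_j$, we have $\liminf t_j\ge1$. Any limit of these bodies lies in $W$. Hence $t_j\to1$ and $y_j\to0$, and we translate again so that $y_j=0$.

The body $t_jW$ overlaps the inscribed bodies that define $r$, so it lies on the inner side of $S_j$. It touches $S_j$, so $t_j\le1$. If $t_j=1$, the strong maximum principle gives $\partial W\subset S_j$, which is impossible because $\Delta$ is connected and noncompact. Thus $\sigma_j=1-t_j>0$.

Near compact subsets of $\partial W\setminus\Lambda$, and for large $j$, no point of $S_j$ lies strictly on the inner side of $G_j$. Indeed, the sheet through such a point would be trapped between $t_j\partial W$ and $G_j$, contrary to multiplicity one.

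*Step 3: linearization.* Identify $\partial W$ with $\mathbb S^2$ by the Gauss map. Over compact subsets of $\mathbb S^2\setminus\Lambda$, the graph $G_j$ is locally strictly convex. It is therefore parametrized by $x=DF+D\varphi_j$, where $F+\varphi_j$ is its 1-homogeneous support function and $\varphi_j\to0$ smoothly. With Hessians restricted to $T\mathbb S^2$, the equation $H_F=1$ becomes

$$\operatorname{tr}\big((D^2F+D^2\varphi_j)^{-1}D^2\varphi_j\big)=0.$$

Since $G_j$ is locally convex and misses the interior of $t_jW$, we have $\varphi_j+\sigma_jF\ge0$. Fix $\nu_0\notin\Lambda$ and put

$$m_j=\sigma_j+(\varphi_j+\sigma_jF)(\nu_0).$$

Then $0<\sigma_j\le m_j\to0$. By the Harnack inequality for $\varphi_j+\sigma_jF$ and Schauder estimates, $\varphi_j/m_j$ converges smoothly on $\mathbb S^2\setminus\Lambda$ to a function $\varphi$. With $\sigma=\lim\sigma_j/m_j$, we have

$$\varphi\ge-\sigma F,\qquad\sigma+(\varphi+\sigma F)(\nu_0)=1.\tag{3.2}$$

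Let $a$ be the cofactor tensor of $D^2F$, which is divergence free on $\mathbb S^2$. The limit equation is

$$\mathcal L\varphi:=\operatorname{tr}(aD^2\varphi)=\operatorname{div}(a\nabla\varphi)+(\operatorname{tr}a)\varphi=0.$$

*Step 4: $\varphi$ is linear.* Let $\gamma\subset\mathbb S^2$ be a small circle about a puncture $e$. The corresponding Jordan curve in $G_j$ has period

$$-\int_\gamma D\varphi_j\times d(DF+D\varphi_j).$$

This tends to zero and belongs to $\{0,\pm f\}$, so it vanishes for large $j$. Dividing by $m_j$ gives $\int_\gamma D\varphi\times d(DF)=0$.

Put $l=\langle e,\nu\rangle$, so that $\mathcal Ll=0$. Substitute $D\varphi=\nabla\varphi+\varphi\nu$ and $e=\nabla l+l\nu$. The $e$-component of the last identity becomes

$$\int_\gamma\langle a(l\nabla\varphi-\varphi\nabla l),\eta\rangle=0,$$

where $\eta$ is the conormal of $\gamma$. Thus $u=\varphi/l$ solves $\operatorname{div}(l^2a\nabla u)=0$ in a punctured disk, is bounded below, and has zero flux. By Bôcher's theorem for such equations (see [10]), a solution bounded below is a smooth solution plus a multiple of the Green function. Zero flux makes that multiple zero. So $\varphi$ extends smoothly to $\mathbb S^2$.

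We now use Hilbert's classical argument. The equation $\mathcal L\varphi=0$ gives $\det D^2\varphi\le0$, with equality only where $D^2\varphi=0$. Integration by parts gives $2\int F\det D^2\varphi=\int\varphi\,\mathcal L\varphi=0$. Hence $\varphi=\langle v,\nu\rangle$ for some $v\in\mathbb R^3$.

*Step 5: a larger body fits.* Let $S_j'=S_j-m_jv$, and call $\operatorname{dist}(x,\mathbb R^3\setminus W)$ the *depth* of $x$. By Step 2, the maximal depth on $S_j'$ tends to zero. By Steps 2–4, the depth on $S_j'$ is $o(m_j)$ outside any neighborhood of $\Lambda\cap\partial W$.

Let $w\in\Lambda\cap\partial W$ have normal $e$. Choose a small closed disk $\mathcal D\subset\partial W$ about $w$, containing no other point of $\Lambda$, on which $\langle\nu,e\rangle\ge1/2$. For small $\theta_0$ and $0<\theta\le\theta_0$, the points of $\mathcal D-\theta e$ have depth between $c\theta$ and $\theta$.

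Fix $\varepsilon>0$. For large $j$, the disk $\mathcal D-\theta_0e$ lies strictly on the inner side of $S_j'$, and $\partial\mathcal D-\theta e$ misses $S_j'$ for $\theta\in[\varepsilon m_j,\theta_0]$. As $\theta$ decreases through this interval, a first contact with $S_j'$ would be an interior tangency between surfaces with the same normal and with $H_F=1$. The strong maximum principle would then put the whole disk in $S_j'$, including its boundary. So there is no contact, and the points of $S_j'$ near $w$ have depth at most $\varepsilon m_j$.

It follows that $S_j'$ misses $(1-o(m_j))W$. The maximality of $t_j$ gives $\sigma=0$. By (3.2), the linear function $\varphi$ is then nonnegative on $\mathbb S^2$ and equal to 1 at $\nu_0$, which is a contradiction. ∎

The next lemma compares the total defect with the flux. We write $|P|$ for the volume of $P$.

**Lemma 3.3.** *Let $p$ be far, and let $P\neq\emptyset$ be a bounded union of components of $\Omega\setminus\overline B_L(p)$ that either contains $\Gamma$ or is disjoint from it. Put $f_P=f$ in the first case and $f_P=0$ in the second. Let $\Delta_P=\Delta\cap P\setminus B_{7L}(p)$. Then*

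$$c\Big(\operatorname{Area}(\Delta_P)+\sup_{x\in P}|x-p|\Big)\le\langle f_P,p\rangle+C.$$

*Proof.* For a smooth vector field $Y$ vanishing near $\overline B_L(p)$, define

$$\operatorname{div}_FY=F(\nu)\operatorname{div}Y-\langle D_\xi Y,\nu\rangle,\qquad\mathcal T(Y)=\int_{\Delta\cap P}\operatorname{div}_FY-2\int_P\operatorname{div}Y.$$

On $\Delta$ we have $d\big(\det(Y,\xi,dx)\big)=(2\langle Y,\nu\rangle-\operatorname{div}_FY)\,dA$. By Stokes' theorem, $\mathcal T(Y)=0$ if $P$ misses $\Gamma$. Otherwise

$$\mathcal T(Y)=-\int_{\partial\Delta}\det(Y,\xi,dx)-2\int_\Gamma\langle Y,\nu_\Gamma\rangle,$$

where $\nu_\Gamma$ points out of $\Omega$. Note that $2\int_\Gamma\nu_\Gamma=-\int_{\partial\Delta}x\times dx$ and that $\partial\Delta$ is homologous to $\partial E$. So in both cases, for every constant vector $v_0$,

$$|\mathcal T(Y)+\langle f_P,v_0\rangle|\le C\sup_\Gamma|Y-v_0|.\tag{3.3}$$

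We first bound the area in the shell $\mathcal S=\{6L\le|x-p|\le7L\}$, by an anisotropic form of the slicing argument of [15]. For $e\in\mathbb S^2$, put

$$a_\pm=DF(\pm e),\qquad v=\frac{a_+-a_-}{\langle a_+-a_-,e\rangle},\qquad z=a_--\langle a_-,e\rangle v.$$

The point $w=z+\langle\xi,e\rangle v$ lies on the segment $[a_-,a_+]\subset W$. Hence the continuous function $g(e,\nu)=F(\nu)-\langle w,\nu\rangle$ is nonnegative. By strict convexity, it vanishes only when $\nu=\pm e$.

Choose a smooth $\psi$ with $0\le\psi'\le1$, such that $\psi=0$ on $(-\infty,2L]$, $\psi'=1$ on $[3L,7L]$, and $\psi'=0$ on $[8L,\infty)$. For $Y=\psi(\langle x-p,e\rangle)v$ we have

$$\operatorname{div}Y=\psi',\qquad\operatorname{div}_FY=\psi'g(e,\nu)+\psi'\langle z,\nu\rangle.$$

The field $\psi'z$ is divergence free because $z\perp e$. Its flux through $\Delta\cap P$ is thus bounded by $C\operatorname{Area}(\Gamma)$. So (3.3) with $v_0=0$ gives

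$$\int_{\Delta\cap P}\psi'g(e,\nu)\le2\int_P\psi'+C.$$

Integrate this over $e\in\mathbb S^2$. For $x\in\mathcal S$ we have $\psi'=1$ on a cap of directions of radius $\pi/3$, so $\int\psi'g\,de\ge c$. For every $x\ne p$ we have $\int\psi'\,de\le C/|x-p|$. Since $\int_P|x-p|^{-1}\le C|P|^{2/3}$, we obtain

$$\operatorname{Area}(\Delta\cap P\cap\mathcal S)\le C(1+|P|^{2/3}).$$

Next take $Y=\phi(x)(x-p)$, where $\phi$ is a cutoff equal to 0 on $B_{6L}(p)$ and to 1 outside $B_{7L}(p)$. Where $\phi\equiv1$, we have $\operatorname{div}_FY=2F(\nu)$ and $\operatorname{div}Y=3$. Using (3.3) with $v_0=-p$, we get

$$2\int_{\Delta_P}F(\nu)\le6|P|+\langle f_P,p\rangle+C(1+|P|^{2/3}).\tag{3.4}$$

Every far point of $P\setminus B_{7L+1}(p)$ equals $\Psi(x,t)$ with $x\in\Delta_P$ and $t\le r(x)$. By (3.1), $3|P|\le\int_{\Delta_P}F(\nu)(1-\delta)+C$. Together with (3.4), this gives

$$2\int_{\Delta_P}F(\nu)\,\delta\le\langle f_P,p\rangle+C(1+|P|^{2/3}).\tag{3.5}$$

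Let $q_1,\dots,q_N$ be a maximal 10-separated set of far points of $\Delta\cap P\setminus B_{7L+5}(p)$. Then $P$ is covered by at most $N+C$ balls of radius 11, so $|P|\le C(N+1)$. The surfaces $S(q_i)$ are disjoint subsets of $\Delta_P$. Lemma 3.2 and (3.5) give

$$cN\le\langle f_P,p\rangle+C(1+N^{2/3}),$$

and Young's inequality absorbs the term $N^{2/3}$ into the left side.

The area bound now follows from (3.4). Each component of $P$ has diameter at most $22(N+C)$, and its closure meets $\overline B_L(p)$ because $\Omega$ is connected. This bounds $\sup_P|x-p|$. ∎

*Proof of Proposition 3.1.* Take $p_n$ and $P_n$ from Proposition 2.3, with all $p_n$ far. Apply Lemma 3.3 to $P_n\setminus\overline B_L(p_n)$, which contains $\Gamma$. We obtain

$$c\Big(\operatorname{Area}\big(\Delta\cap P_n\setminus B_{7L}(p_n)\big)+|p_n|\Big)\le\langle f,p_n\rangle+C.\tag{3.6}$$

Since $|p_n|\to\infty$, this proves $f\ne0$.

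For $x\in\Omega\setminus P_1$, let $n=n(x)$ be the last index with $x\notin P_n$. The ball $\overline B_L(p_n)$ contains $\overline B_{L/2}(p_n)$ and $\overline B_{L/2}(p_{n+1})$. If $x$ lies outside it, the component of $x$ in $\Omega\setminus\overline B_L(p_n)$ is contained in $P_{n+1}\setminus P_n$. That component is bounded and misses $\Gamma$. By Lemma 3.3 with $f_P=0$, in all cases $|x-p_{n(x)}|\le C_1$ for a constant $C_1$. Combined with (3.6), this gives $c|x|\le\langle f,x\rangle+C$ on $E$.

Given a large $R$, let $m$ be the first index such that $|p_n|>R+C_1+7L$ for all $n\ge m$. Then $|p_m|\le R+C$. Each $x\in\Omega\cap B_R(0)$ either lies in $P_1$ or has $n(x)<m$, and so $x\in P_m\setminus B_{7L}(p_m)$. Now (3.6) gives the upper area bound. The lower bound follows from Lemma 2.4(a), since $\Delta$ is connected and unbounded. This proves Proposition 3.1, and with it Theorem 1.1. ∎

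## 4. Proof of Theorem 1.2.

We now work in setting (B), where the volume of the mean convex side gives a uniform local bound.

**Lemma 4.1.** *For far $q$, we have $\int_{\Delta\cap B_1(q)}(1+|A|^2)\le C$.*

*Proof.* Write $\mathcal A(q,s)=\operatorname{Area}(\Delta\cap B_s(q))$. We first show that, for $s\le s_0/2$ and $\varepsilon\le1/3$,

$$\mathcal A(q,s)\le C\varepsilon^2\mathcal A(q,8s)+C\varepsilon^{-2}s.\tag{4.1}$$

Put $\varrho=\varepsilon s$. Call $x\in\Delta\cap B_s(q)$ *good* if $|A|<1/\varrho$ on the intrinsic ball of radius $\varrho$ about $x$, and *bad* otherwise.

Choose a maximal intrinsically $\varrho$-separated subset of $\{|A|\ge1/\varrho\}\cap B_{s+\varrho}(q)$. By Lemma 2.4(c), it has $N\le C\int_{\Delta\cap B_{2s}(q)}|A|^2$ points. All bad points lie in its intrinsic $2\varrho$-neighborhood.

On that neighborhood, use polar coordinates about the nearest of the $N$ points. The Jacobi equation $J''=-KJ$ gives $J(t)\le t\big(1+\int_0^tK^-J\big)$. So the neighborhood has area at most

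$$4\pi\varrho^2N+2\varrho^2\int_{\Delta\cap B_{2s}(q)}K^-.$$

By the Gauss equation and Lemma 2.4(b), this is at most $C\varepsilon^2\mathcal A(q,8s)$.

At a good point $x$ we construct a one-sided neighborhood, as in [19]. An intrinsic disk of radius $c\varrho$ about $x$ is a graph with scale-invariant derivative bounds. Let $\zeta\ge0$ be a cutoff supported in this disk, equal to 1 on the concentric disk of half the radius, with $|\nabla^k\zeta|\le C\varrho^{-k}$ for $k\le2$.

Push the disk a distance $t\varrho^2\zeta$ in the direction $-\nu$. This changes its mean curvature by $O(t)$, so the mean curvature in the direction of motion stays positive for $t\le c$. For small $t>0$ the displaced part lies in the interior of $\Omega$. At a first contact with $\Delta$, the surface $\Delta$ would lie ahead of the moving disk and would have mean curvature $-H$ in the direction of motion. This violates the comparison principle.

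Hence $\Omega$ contains a ball of radius $c\varrho^2$ tangent to $\Delta$ at $x$. The inward normal segments of length $c\varrho^2/2$ from the good points are therefore disjoint. They lie in $B_{2s}(q)$, and the normal exponential map has Jacobian at least $c$ along them. So the good points have area at most $Cs^3/\varrho^2$, which proves (4.1).

Fix a far $q_0$, and let $\Theta$ be the supremum of $\mathcal A(q,s)$ over the pairs with $\operatorname{dist}(q,q_0)+16s\le s_0$. It is finite by properness. For such a pair, $B_{8s}(q)$ is covered by a bounded number of balls $B_{s/2}(q')$ with $q'\in B_{8s}(q)$, and each $(q',s/2)$ is again such a pair. So (4.1) gives $\Theta\le C\varepsilon^2\Theta+C\varepsilon^{-2}$. A small fixed $\varepsilon$ yields $\Theta\le C$. The lemma follows from Lemma 2.4(b) and a finite covering. ∎

We use the following facts from Abresch and Rosenberg [1]; see also [7, 8]. A surface of constant mean curvature in $\mathbb E(\kappa,\tau)$ carries a holomorphic quadratic differential $Q$ with $|Q|\le C(1+|A|)$. If the surface is complete, $4H^2+\kappa>0$ and $Q\equiv0$, then it is a rotational sphere.

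Let $M$ be as in Theorem 1.2. If $M$ is a sphere, then $Q\equiv0$ and we are done. Suppose instead that $M$ is a plane, and let $E$ be the complement of an open disk in $M$. Take $p_n$ and $P_n$ from Proposition 2.3.

Fix a smooth $\psi\colon X\to[0,1]$ that vanishes near $\overline B_{L/2}(o)$ and equals 1 outside $B_L(o)$. For large $n$, define $\phi_n(x)=\psi(p_n^{-1}x)$ on $\Delta\cap P_n$, $\phi_n=1$ on $M\setminus\Delta$, and $\phi_n=0$ elsewhere. These functions are smooth and compactly supported on $M$. They equal 1 on any given compact set for large $n$, and $\nabla\phi_n$ is supported in $\overline B_L(p_n)$. By Lemma 4.1,

$$\int_M|\nabla\phi_n|^2+\int_M|Q|^{1/2}|\nabla\phi_n|\le C.\tag{4.2}$$

The average of $N$ of these functions whose gradients have disjoint supports has Dirichlet energy at most $C/N$. So $M$ is parabolic, and hence conformally $\mathbb C$. Write $Q=h(z)\,dz^2$ with $h$ entire.

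By (4.2) and the coarea formula, $\int|h|^{1/2}|dz|\le C$ over some regular level set of $\phi_n$. For any given disk in $\mathbb C$ and large $n$, this level set contains a Jordan curve $\gamma_n$ whose interior $\mathcal D_n$ contains that disk. Since $\log|h|$ is subharmonic, the isoperimetric inequality of Carleman and Beckenbach–Radó [2] gives

$$4\pi\int_{\mathcal D_n}|h|\le\Big(\int_{\gamma_n}|h|^{1/2}|dz|\Big)^2\le C.$$

Thus $h$ is an integrable entire function, so $h\equiv0$. Then $M$ is a rotational sphere, contrary to our assumption. This proves Theorem 1.2. ∎
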